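\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[2]

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\al{\alpha}
\def\be{\beta}
\def\ep{\epsilon}
\def\ga{\gamma}
\def\si{\sigma}
\def\la{\lambda}
\def\te{\theta}
\def\om{\omega}
\def\Om{\Omega}
\def\La{\Lambda}
\def\dif{\partial}
\def\lr#1{\langle{#1}\rangle}
\def\Tr{{\rm Tr}^+}
\def\re{{\mathsf{Re}}\,}
\def\im{{\mathsf{Im}}\,}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cF{{\mathcal F}}
\def\cS{{\mathcal S}}
\def\diag{{\rm diag}}
\def\tn#1{|\!|\!|{#1}|\!|\!|}

\title{Sufficiency of the strict Ivrii-Petkov-H\"ormander condition for second order hyperbolic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

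\begin{document}

\maketitle

\begin{abstract}
At a non-effectively hyperbolic double characteristic, $C^\infty$ well-posedness of the Cauchy problem forces the subprincipal symbol to be real and to have modulus at most the positive trace of the Hamilton map. The strict form of this condition was known to be sufficient only under restrictions on the double characteristic set, on the spectral type of the Hamilton map and on the bicharacteristics. For second order operators with real subprincipal symbol we prove that it is sufficient with none of these restrictions. Effectively hyperbolic points may be present as well, and the subprincipal symbol may be complex if its imaginary part satisfies a Levi condition near the non-effectively hyperbolic points. In particular, bicharacteristics tangent to the double characteristic manifold do not obstruct $C^\infty$ well-posedness when the inequality is strict. The proof uses an energy built from Mehler's formula.
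\end{abstract}

\section{Introduction}

Consider
\[
P=-D_t^2+\sum_{j+|\al|\leq 2,\;j\leq 1}a_{j\al}(t,x)D_x^{\al}D_t^j
\]
with $C^\infty$ coefficients near the origin of $\R^{1+n}$, and suppose that the principal symbol $p(t,x,\tau,\xi)$ has only real roots in $\tau$. We call the Cauchy problem $C^\infty$ well posed near the origin if there are $c,T>0$ such that, for $|t_0|<T$ and all smooth $f,u_0,u_1$, the problem $Pu=f$, $D_t^ju(t_0)=u_j$ $(j=0,1)$ has exactly one smooth solution in $\{t\geq t_0,\ |x|\leq c(T-t)\}$.

Let $\Sigma=\{p=dp=0,\ \xi\neq 0\}$ be the set of double characteristics, $P_{sub}$ the subprincipal symbol and $F_p(\rho)=\frac12dH_p(\rho)$, $\rho\in\Sigma$, the Hamilton map. If $F_p(\rho)$ has a nonzero real eigenvalue, $p$ is called effectively hyperbolic at $\rho$. When this happens on all of $\Sigma$, the problem is well posed whatever the lower order terms are (\cite{Iw}, \cite{Ni:eff}, \cite{Ni:JPDO}). At any other $\rho\in\Sigma$ the nonzero eigenvalues are $\pm i\mu_j$ with $\mu_j>0$, and by Ivrii and Petkov \cite{IP} and H\"ormander \cite{Ho1} well-posedness requires
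\begin{equation}
\label{eq:IPH}
\im P_{sub}(\rho)=0,\qquad |P_{sub}(\rho)|\leq \Tr F_p(\rho)=\textstyle\sum_j\mu_j .
\end{equation}
This is the IPH condition. It is called strict if the inequality is strict.

The converse has been studied since \cite{Iv} and \cite{Ho1}. The strict IPH condition is known to be sufficient under the following hypotheses (\cite[Theorem 5.1]{Ni:book}): $\Sigma$ is a manifold on which $p$ vanishes exactly to second order, the symplectic form has constant rank on $\Sigma$, the spectral type of $F_p$ is non-effective and locally constant, and no bicharacteristic is tangent to $\Sigma$. Special changes of spectral type are treated in \cite{BPP}, \cite{Ni:RIMS}, \cite{LL}, \cite{BN:geo}, under structural assumptions which exclude tangent bicharacteristics. If a tangent bicharacteristic exists, Ivrii's factorization of $p$, on which the energy estimates rest, is not available, and the positive results concern Gevrey classes. For such operators one has well-posedness up to the order $5$ under the Levi condition (\cite{BN:g5}, \cite{Ni:book}), and up to the order $3$ for arbitrary lower order terms, a result recently established in every codimension by Nishitani \cite{Ni:comp}. Several model operators with tangent bicharacteristics are $C^\infty$ ill posed for all constant lower order terms (\cite{Ni:note}, \cite{BN:notes}). These models all have $\Tr F_p=0$ at the points of tangency.

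We show that none of the geometric hypotheses is needed.

\begin{thm}
\label{thm:main}
Assume that at each $\rho\in\Sigma$ lying over the origin, either $p$ is effectively hyperbolic, or
\begin{gather}
\label{eq:strict}
|P_{sub}(\rho)|<\Tr F_p(\rho),\\
\label{eq:Levi}
|\im P_{sub}|\leq C|\dif_\tau p|\quad\text{on $\{p=0\}$ near $\rho$}.
\end{gather}
Then the Cauchy problem for $P$ is $C^\infty$ well posed near the origin.
\end{thm}

Nothing is assumed about the set $\Sigma$. Condition \eqref{eq:Levi} is void if $P_{sub}$ is real, so for such operators Theorem \ref{thm:main} and \eqref{eq:IPH} decide well-posedness unless $|P_{sub}|=\Tr F_p$ at a non-effectively hyperbolic point. If $p$ vanishes exactly to second order on a manifold $\Sigma$, then $|\dif_\tau p|$ is comparable on $\{p=0\}$ to the distance from $\Sigma$, and we obtain

\begin{cor}
\label{cor:manifold}
Assume that $\Sigma$ is a manifold on which $p$ vanishes exactly to second order. If the strict IPH condition holds on $\Sigma$, the Cauchy problem for $P$ is $C^\infty$ well posed near the origin.
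\end{cor}

For example, let $n=3$, $\mu_1>0$, $S\in\C$ and
\begin{gather*}
P_{mod}=-D_t^2+2x_1D_tD_3+D_1^2+x_1^3D_3^2,\\
P=P_{mod}+\mu_1(D_2^2+x_2^2D_3^2)+SD_3 .
\end{gather*}
Here $P$ has a tangent bicharacteristic, $\Tr F_p=\mu_1|\xi_3|$ and $P_{sub}=S\xi_3$. Operators of this form with $S\notin[-\mu_1,\mu_1]$ show in \cite{Ni:comp} that the Gevrey order $3$ cannot be improved. For $-\mu_1<S<\mu_1$, Corollary \ref{cor:manifold} gives $C^\infty$ well-posedness. Equality cannot be allowed in \eqref{eq:strict}, because $P_{mod}$ satisfies \eqref{eq:IPH} with both sides zero and is ill posed (\cite{BN:g5}, \cite{Ni:book}). Deleting $x_1^3D_3^2$ from $P_{mod}$ restores well-posedness and changes neither $F_p$ nor $P_{sub}$, so these two invariants cannot decide the case of equality.

The case $P_{sub}=0$ gives the following statement, which is false without the assumption on $F_p$ by \cite{CS}.

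\begin{cor}
Let $P=-D_t^2+\sum D_ia_{ij}(t,x)D_j$, where $(a_{ij})$ is a smooth, real, symmetric, nonnegative matrix. If $F_p$ is not nilpotent at any point of $\Sigma$ over the origin, the Cauchy problem is $C^\infty$ well posed near the origin.
\end{cor}

Condition \eqref{eq:Levi} is not necessary in general. In the special situations of \cite{Ni:RIMS} and \cite{LL}, $\im P_{sub}$ may be as large as the real eigenvalue of $F_p$ near a transition point, and Theorem \ref{thm:main} does not cover this.

The main new ingredient is an energy which requires no factorization of $p$. For a quadratic symbol $q+E$ we integrate Mehler's formula for $e^{-\si(q+E)}$ over imaginary $\tau$ and over $\si>0$. The integrand decays like $e^{-\si(E+\Tr F)}$. Hence the strict IPH condition makes the resulting conserved form a \emph{smooth} function of the coefficients of $q$, even where the Jordan form of $F$ changes. We can therefore insert the $2$-jet of $p$ into it with acceptable errors. If $F$ has a small real eigenvalue $\mu$, the integral must be stopped at $\si=1/\mu$. This leaves an error of size $e^{-c/\mu}$, which we control by a commutator estimate.

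Several ideas are borrowed. Mehler's formula for general quadratic forms is in \cite{Ho:Meh}, and the integral over $\si$ is the proper time integral of \cite{Sch}. Positive conserved forms are obtained from the Cauchy data of a Wick rotated Green function in \cite{GW}, for analytic Klein-Gordon operators. The commutator estimate is of the type used near normally hyperbolic trapped sets (see \cite{WZ}). At effectively hyperbolic points we follow Nishitani's method of weights \cite{Ni:eff}, \cite{Ni:JPDO}. The facts needed from the Weyl calculus are collected in the Appendix.

\section{Preliminaries}

Write $X=(x,\xi)$, $Y=(t,X)$, $Z=(Y,\tau)$, and let $f^w$ be the Weyl quantization of $f$. The classes $S(m)$ and the norms $\|\cdot\|_m$ refer to the Euclidean metric and are defined in the Appendix. The letters $c,C,N$ denote positive constants, which may depend on the number of derivatives involved.

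\subsection{Reduction}

Changing the $x$ coordinates along the flow of a real vector field, we can assume that
\begin{equation}
\label{eq:P}
P=-D_t^2+(a+b)^w+b_0(t,x)D_t+b_1(t,x),
\end{equation}
where $a(Y)\geq 0$ is a quadratic form and $b(Y)$ a linear form in $\xi$. Such a change alters $P_{sub}$ by a linear combination of $\dif_\tau p$ and $\dif_\xi p$, which is $O(\sqrt a)$ on $\{p=0\}$. Thus the hypothesis of Theorem \ref{thm:main} implies that at a non-effectively hyperbolic point $\rho=(Y_0,0)$
\begin{equation}
\label{eq:hyp}
\re b(Y_0)>-\Tr F_p(\rho),\qquad |\im b|\leq C\sqrt a\quad\text{near }Y_0 .
\end{equation}
By compactness and the continuity of the eigenvalues, this holds at all non-effectively hyperbolic points over a neighborhood of the origin. Choose $0\leq\chi(t,x)\leq 1$ supported there, such that $\{\chi=1\}$ is a closed ball centered at the origin. Replace $a$ by $\chi a+(1-\chi)|\xi|^2$ and $b,b_j$ by $\chi b,\chi b_j$. The new double characteristics lie over this ball, where $1-\chi$ vanishes to infinite order. We may therefore assume that $P$ is defined on $\R^{1+n}$, equals $-D_t^2+|D_x|^2$ outside a compact set, and satisfies \eqref{eq:hyp} at every non-effectively hyperbolic point.

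\subsection{Quadratic symbols}
\label{sec:quad}

Let $A(Y)\geq 0$ be a polynomial of degree at most $2$ whose Hessian $Q$ lies in a fixed bounded set, and put $q=-\tau^2+A$. Write $A=|\phi|^2$ with $\phi$ affine and $\R^{2n+2}$-valued, and set
\[
\Phi=(\tau,\phi)=\Phi(0)+MZ,\qquad \eta=\diag(-1,1,\ldots,1),
\]
so that $q=\Phi\cdot\eta\Phi$. With $H_f=J\nabla f$ and $\{f,g\}=H_fg$, define
\[
F=F_Q=JM^T\eta M,\qquad B=MJM^T\eta .
\]
Then $F$ is the Hamilton map of $q$, $\eta B$ is skew symmetric and $H_q\Phi=2B\Phi$. The matrices $F$ and $B$ are bounded and have the same nonzero eigenvalues, with the same multiplicities. These are purely imaginary, except possibly for one pair $\pm\mu$ of simple real eigenvalues (\cite[Theorem 21.5.3]{Ho:book}). We put $\mu(Q)=\mu>0$ if such a pair exists, and $\mu(Q)=0$ otherwise. Both $\mu(Q)$ and $\Tr F_Q$ are continuous.

\begin{lem}
\label{lem:real}
Let $\mu=\mu(Q)>0$. There are eigenvectors $z_\pm(Q)$ of $F$ for $\pm\mu$ with $\tau$ component $1$, and a number $d(Q)$ with $c\mu^N\leq d\leq 2$, such that $\ell_\pm=-z_\mp\cdot\nabla q/2$ and $q_\perp=q+2\ell_+\ell_-/d$ satisfy
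\begin{gather*}
\{q,\ell_\pm\}=\pm 2\mu\ell_\pm,\qquad \{\ell_+,\ell_-\}=\mu d,\\
q_\perp\geq 0,\qquad \tau^2+A\leq Cd^{-2}(\ell_+^2+\ell_-^2+q_\perp).
\end{gather*}
The functions $\mu,z_\pm,d$ and their derivatives in $Q$ are $O(\mu^{-N})$. Moreover $f=(\ell_--\ell_+)/2\mu$ is independent of $\tau$, and $\dif_tf=1$, $\frac12H_f^2A=1-d/2$.
\end{lem}

\begin{proof}
The real eigenvectors of $B$ for $\pm\mu$ are null vectors of $\eta$, so they can be taken in the form $\zeta_\pm=(1,\zeta_\pm')$ with $|\zeta_\pm'|=1$. Put $z_\pm=\pm\mu^{-1}JM^T\eta\zeta_\pm$ and $d=-\zeta_+\cdot\eta\zeta_-=1-\zeta'_+\cdot\zeta'_-$. Then
\[
Mz_\pm=\zeta_\pm,\quad Fz_\pm=\pm\mu z_\pm,\quad \ell_\pm=-\zeta_\mp\cdot\eta\Phi,\quad H_{\ell_\pm}\Phi=\pm\mu\zeta_\mp ,
\]
which gives the brackets. It also gives $H_f\Phi=-(1,\bar\zeta)$, where $\bar\zeta=(\zeta_+'+\zeta_-')/2$ has $|\bar\zeta|^2=1-d/2$, and hence the last assertion.

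Write $\Phi=(\ell_+\zeta_++\ell_-\zeta_-)/d+\Psi$. Then $\Psi=(\Psi_0,\Psi')$ is $\eta$-orthogonal to $\zeta_\pm$, so $\Psi_0=\bar\zeta\cdot\Psi'$ and $q_\perp=\Psi\cdot\eta\Psi\geq d|\Psi|^2/4$. This proves the two inequalities.

The eigenvalues $\pm\mu$ are at distance at least $\mu$ from the rest of the spectrum. By Cauchy's formula and Cramer's rule, the corresponding spectral projections of $B$ and $F$, and the $Q$ derivatives of the latter, are $O(\mu^{-N})$. The projection for $B$ is $-\zeta_\pm\zeta_\mp^T\eta/d$, which has norm $2/d$. Near a given $Q_1$, the vector $z_\pm(Q)$ is the projection of $z_\pm(Q_1)$ divided by its $\tau$ component, and $d=-z_+\cdot q''z_-/2$. The remaining bounds follow.
\end{proof}

\subsection{Localized operators}

After localization at a frequency $\la\approx\ep^{-2}$ and rescaling, $P$ becomes
\[
\hat P=-D_t^2+(A+E)^w,
\]
where $A(Y)\geq 0$ and $E(Y)$ are smooth on $\R^{1+2n}$ and
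\begin{equation}
\label{eq:AE}
|\dif^\al A|\leq C_\al\ep^{|\al|-2}\quad(|\al|\geq 2),\qquad |\dif^\al E|\leq C_\al\ep^{|\al|}.
\end{equation}
Put $\om=(1+A)^{1/2}$. Since $|\nabla A|^2\leq CA$, the function $\om$ is a weight with $\nabla\om\in S(1)$. For $U=(u_0,u_1)$ let
\[
\tn{U}_m^2=\|u_0\|_{m\om}^2+\|u_1\|_m^2 .
\]
Fix a symmetric matrix $Q_0\geq 0$ and $E_0\in\R$. We distinguish three cases.
\begin{itemize}
\item[(a)] $\mu(Q_0)=0$, $E_0>-\Tr F_{Q_0}$, $E$ is real and $\|A''-Q_0\|+|E-E_0|\leq\delta$.
\item[(b)] $\mu(Q_0)>0$ and $\|A''-Q_0\|\leq\delta$.
\item[(c)] $A\geq c\,\ep^{-2}$.
\end{itemize}

\begin{pro}
\label{pro:local}
There are $\delta,\ep_0,C>0$, depending only on $Q_0$, $E_0$, $c$ and the $C_\al$, with the following property. In each of the three cases, if $\ep\leq\ep_0$, there is a weight $m(Y)$, uniform in $\ep$ and satisfying $m^{\pm1}\leq C\om^C$, such that
\begin{equation}
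\label{eq:local}
\ga^2\int e^{-2\ga t}\tn{U}_m^2\,dt\leq C\int e^{-2\ga t}\|\hat Pu\|_m^2\,dt,\qquad U=(u,D_tu),
\end{equation}
for all $\ga\geq C\ep$ and $u\in C_0^\infty(\R;\cS(\R^n))$. In case {\rm(a)} one can take $m=\om^{-1/2}$.
\end{pro}

Sections \ref{sec:W} and \ref{sec:comp} are devoted to case (a).

\section{Symbols $W$ and $R$}
\label{sec:W}

Let $\cJ$ be the set of jets $(A,V,Q,E)$ such that $A+V\cdot Y+QY\cdot Y/2\geq 0$ for all $Y$ and $\|Q-Q_0\|+|E-E_0|\leq\delta_0$. We take $\delta_0$ so small that
\[
\mu(Q)\leq 1/2,\qquad E+\Tr F_Q\geq c_0>0\quad\text{on }\cJ .
\]
The set $\cJ$ is convex with nonempty interior, and $|V|^2\leq CA$ on $\cJ$. Let $\Gamma^r$ be the space of functions on $\cJ$, smooth up to the boundary, such that
\[
|\dif_A^j\dif_V^\al\dif_{Q,E}^{\al'}f|\leq C_{j\al\al'}\,\om^{r-2j-|\al|},\qquad \om=(1+A)^{1/2}.
\]
In this section $A(Y)$ is a nonnegative quadratic polynomial with Hessian $Q$, and $E$ is constant. We identify a function $f$ on $\cJ$ with the symbol $f(A(Y),\nabla A(Y),Q,E)$. Then $\dif_{Y_j}$ acts as ${\mathsf D}_j=V_j\dif_A+\sum_lQ_{jl}\dif_{V_l}$, which maps $\Gamma^r$ into $\Gamma^{r-1}$.

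\subsection{Mehler's formula}

With the notation of Section \ref{sec:quad} we define, for $\si>0$ and $\si\mu\leq 1$,
\[
k=\exp\big(-\Phi\cdot\eta T\Phi-\si E-\varphi_0\big),\quad T=\frac{\tan\si B}{B},\quad \varphi_0=\frac12\log\det\cos\si B .
\]
The matrix $\eta T$ is symmetric.

\begin{lem}
\label{lem:heat}
We have $(q+E)\#k=k\#(q+E)=-\dif_\si k$.
\end{lem}

\begin{proof}
Regard $k$ as a function of $\Phi$. The bracket $\{q,k\}=2B\Phi\cdot\dif_\Phi k$ vanishes because $\eta TB$ is skew symmetric. Hence
\[
q\#k=k\#q=qk+\tfrac14{\rm tr}(B^2\eta\,\dif_\Phi^2k)=\big(\Phi\cdot\eta(1+B^2T^2)\Phi-\tfrac12{\rm tr}(B^2T)\big)k .
\]
It remains to note that $\dif_\si T=1+B^2T^2$ and $\dif_\si\varphi_0=-\frac12{\rm tr}(B^2T)$.
\end{proof}

Call a function of $(\si,Q)$ \emph{moderate} if it and each of its $Q$ derivatives is $O(\lr{\si}^N)$ for $\si\mu\leq1$.

\begin{lem}
\label{lem:gauss}
One can write $\Phi\cdot\eta T\Phi=-\be(\tau-\tau_*)^2+\varphi$ with the following properties. The functions $(\be-\si)/\si^3$ and $\varphi_0/\si^2$ are moderate. The functions $\tau_*/\si^2$ and $(\varphi-\si A)/\si^3$ are a linear and a quadratic form in $V=\nabla A$ with moderate coefficients. Finally
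\[
\be\geq\si,\qquad \varphi\geq c\,\si\lr{\si}^{-N}A,\qquad \si E+\varphi_0\geq c_0\si-C .
\]
\end{lem}

\begin{proof}
Let $h$ be holomorphic in $|\re z|<\pi/2$, with polynomial growth in closed substrips. Apply Cauchy's formula on the boundary of the $1/4$-neighborhood of the spectrum of $\si F$, and bound the resolvent by Cramer's rule. This shows that $h(\si F)$ is moderate, and in the same way $\|h(\si B)\|\leq C\lr{\si}^N$. The assertions on $\varphi_0$ follow, since $\varphi_0=\frac12{\rm tr}\log\cos\si F$ and $e^{\varphi_0}=\cos\si\mu\prod_j\cosh\si\mu_j$.

The coefficient of $-\tau^2$ is $\be=T_{00}$, and
\[
\dif_\si T=(\cos\si B)^{-2}=\int_\R e^{s\si B}\frac{s\,ds}{2\sinh(\pi s/2)} .
\]
The measure here is a probability measure, and $e^{s\si B}$ is a Lorentz transformation connected to the identity, so its $00$ entry is at least $1$. Thus $\be\geq\si$. With $h(z)=(\tan z-z)/z^3$ we have
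\[
\Phi\cdot\eta T\Phi=\si q+\tfrac14\si^3\,\nabla q\cdot Fh(\si F)J\nabla q,\qquad \nabla q=(V,-2\tau),
\]
and completing the square gives the stated form of $\be$, $\tau_*$ and $\varphi$.

The matrix $\eta T/\si$ is invertible for $\si\mu\leq1$ and tends to $\eta$ as $\si\to0$, so it has exactly one negative eigenvalue. The $00$ entry of $\eta T$ is negative, hence its Schur complement is positive definite. The inverse of this complement is a block of $(\eta T)^{-1}$, and $\varphi$ is its quadratic form evaluated at $\phi$. Therefore $\varphi\geq|\phi|^2/\|B\cot\si B\|\geq c\si\lr{\si}^{-N}A$.
\end{proof}

\subsection{Construction of $W$}

If $f$ is a polynomial multiple of $k$, put $[f]=\pi^{-1}\int_\R f(Y,i\te)\,d\te$. Define
\[
K=(K_{ij})_{i,j=0,1}=\begin{pmatrix}[\tau\#k\#\tau]&[\tau\#k]\\ {[k\#\tau]}&[k]\end{pmatrix},\qquad
\tilde K=\begin{pmatrix}-\dif_t[k]&i[k]\\ -i[k]&0\end{pmatrix}.
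\]
By Lemma \ref{lem:gauss} these are Hermitian matrices depending only on $\si$ and the jet:
\begin{equation}
\label{eq:K}
\begin{gathered}
K_{11}=[k]=(\pi\be)^{-1/2}e^{-\varphi-\si E-\varphi_0},\qquad K_{01}=(\tau_*+D_t/2)[k],\\
K_{00}=\big(\tau_*^2-(2\be)^{-1}+\dif_t^2/4\big)[k].
\end{gathered}
\end{equation}
Let $\chi\in C^\infty(\R)$ be $1$ for $s\leq1/2$ and $0$ for $s\geq 1$, and set
\begin{align*}
W&=\lim_{s\to+0}\Big(\int_s^\infty\chi(\si\mu)K\,d\si+\diag\big((\pi s)^{-1/2},0\big)\Big),\\
R&=-\int_0^\infty\mu\chi'(\si\mu)\tilde K\,d\si .
\end{align*}
The equation $\hat Pu=0$ reads $D_tU={\mathcal A}^wU$, and for its solutions the time derivative of $(W^wU,U)$ is $((\cL W)^wU,U)$, where
\[
{\mathcal A}=\begin{pmatrix}0&1\\A+E&0\end{pmatrix},\qquad \cL W=\dif_tW+i(W\#{\mathcal A}-{\mathcal A}^*\#W).
\]

\begin{pro}
\label{pro:W}
We have $\cL W=R$ and
\[
\big(W-\diag(\om,\om^{-1})\big)_{ij}\in\Gamma^{-1-i-j};
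\]
in particular $W_{ij}\in\Gamma^{1-i-j}$. All derivatives of $R$ on $\cJ$ are $O(\mu^l\om^{-l})$ for every $l$.
\end{pro}

\begin{proof}
Let $\si\geq1$. On the support of $\chi'(\si\mu)$ we have $\mu\approx1/\si$, so $\chi(\si\mu)$ and $\mu\chi'(\si\mu)$ are moderate by Lemma \ref{lem:real}. By Lemma \ref{lem:gauss}, every derivative of the two integrands is bounded by
\[
C\si^N\om^Ne^{-c_0\si-c\si^{-N}A}\leq C_l\,\om^{-l}e^{-c_0\si/2}.
\]
Since the integrand of $R$ vanishes for $\si\leq1/(2\mu)$, the assertion on $R$ follows.

Let $\si\leq1$, so that $\chi(\si\mu)=1$. Write $f=O_*(\si^r)$ if $|\dif_A^j\dif_V^\al\dif_{Q,E}^{\al'}f|\leq C\si^{r+j+|\al|/2}e^{-c\si A}$ for all $j,\al,\al'$. Then ${\mathsf D}f=O_*(\si^{r+1/2})$, and $\int_0^1f\,d\si\in\Gamma^{-2r-2}$ if $r>-1$. Put $k_0=(\pi\si)^{-1/2}e^{-\si\om^2}$. Lemma \ref{lem:gauss} and \eqref{eq:K} give
\[
K_{11}=k_0+O_*(\si^{1/2}),\quad K_{01}=O_*(1),\quad K_{00}=-k_0/(2\si)+O_*(\si^{-1/2}).
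\]
The terms containing $k_0$, integrated over $(s,\infty)$, contribute exactly $\diag(\om,\om^{-1})$ to the limit. This proves the assertion on $W$.

Put $H=A+E$. We have $\dif_t[f]=i[\tau\#f-f\#\tau]$. Also $[H\#f]=H\#[f]$ and $[f\#H]=[f]\#H$, because $\tau$ derivatives integrate to zero. Hence $(\cL K)_{11}=0$, and Lemma \ref{lem:heat} gives
\begin{align*}
(\cL K)_{01}&=\dif_tK_{01}+i(K_{00}-H\#K_{11})=-i[(q+E)\#k]=i\dif_\si[k],\\
(\cL K)_{00}&=\dif_tK_{00}+i(K_{01}\#H-H\#K_{10})\\
&=i[\tau\#k\#(q+E)-(q+E)\#k\#\tau]=-\dif_\si\dif_t[k].
\end{align*}
Thus $\cL K=\dif_\si\tilde K$. We integrate by parts in $\si$. Since $[k]=(\pi\si)^{-1/2}(1+O(\si))$ in $C^\infty(\R^{1+2n})$, the boundary term $-\tilde K|_{\si=s}$ and $\cL\,\diag((\pi s)^{-1/2},0)$ cancel in the limit. Therefore $\cL W=R$.
\end{proof}

\subsection{Positivity}

\begin{pro}
\label{pro:pos}
There is $c_1>0$ such that, for every nonnegative quadratic polynomial $A$ with Hessian $Q_0$, for $E=E_0$ and for every $t$,
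\[
(W^wU,U)\geq c_1\tn{U}_{\om^{-1/2}}^2,\qquad U\in\cS(\R^n)^2 .
\]
\end{pro}

\begin{proof}
By Proposition \ref{pro:W} and \eqref{eq:wick},
\[
(W^wU,U)\geq\tn{U}_{\om^{-1/2}}^2-C\tn{U}_{\om^{-1}}^2\geq\tfrac12\tn{U}_{\om^{-1/2}}^2-C'\tn{U}_{\om^{-2}}^2 .
\]
It is therefore enough to prove that
\begin{equation}
\label{eq:weak}
\|u_0\|^2+\|u_1\|_{\om^{-2}}^2\leq C(W^wU,U),
\end{equation}
and after a translation we may take $t=0$.

The group $e^{sB}$ preserves the closed forward cone of $\eta$. By the Perron-Frobenius theorem $B$ has an eigenvector $\zeta=(1,\zeta')$ with $|\zeta'|\leq1$, and $B\zeta=0$ because $\mu=0$. Put $\psi=\zeta'\cdot\phi$. Then $z=\tau-\psi=-\zeta\cdot\eta\Phi$ Poisson commutes with all components of $\Phi$. In particular $\psi$ is independent of $t$, and $\psi^2\leq A$. In the affine symplectic coordinates $(t,z,X+tH_\psi)$ the symbols $q$ and $k$ are independent of $t$, and at $t=0$
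\[
q=-z^2-2z\psi+G,\qquad G(X)=A(0,X)-\psi^2(X)\geq0 .
\]
In these coordinates $F$ is block triangular with diagonal blocks $0$, $F_G$, $0$. Hence $\Tr F_G=\Tr F$, and the normal form of a nonnegative quadratic form gives $H_0:=G^w+E\geq c_0$.

Let $k_z(X)=k(0,X,\psi(X)+z)$ with $z=i\te$, and let $\Phi_1=(\psi,\phi)$. Then
\[
k_z=\exp\big(-\be\te^2-2i\te(\eta T\Phi_1)_0-\Phi_1\cdot\eta T\Phi_1-\si E-\varphi_0\big).
\]
The $\eta$-orthogonal space of $\zeta$ contains $\Phi_1$ and is invariant under $B$, and $\eta\geq0$ on it. Since $\eta\,\dif_\si T=((\cos\si B)^{-1})^T\eta(\cos\si B)^{-1}$, it follows that $\Phi_1\cdot\eta T\Phi_1\geq0$. So the seminorms of $k_z$ in $S(1)$ are $O(\lr{\si}^Ne^{-c_0\si-\si\te^2/2})$. By Lemma \ref{lem:heat}, continued analytically in $z$, the operator $\int_0^\infty k_z^w\,d\si$ is a right inverse of $H_0-2z\psi^w-z^2$ on $\cS$. Put
\[
g=u_1+\psi^wu_0,\qquad v=\int_0^\infty k_z^w(zu_0+g)\,d\si,\qquad y=zv+u_0 .
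\]
Then
\begin{equation}
\label{eq:vy}
u_0=y-zv,\qquad g=H_0v-2z\psi^wv-zy .
\end{equation}

In the definition of $K$ we may move the line of integration to $\tau=\psi(X)+i\te$. As $k$ is independent of $t$ in the new coordinates, $\tau\#k$ becomes $(z+\psi)\#k_z$, and similarly on the right. Hence
\[
(K^wU,U)=\frac1\pi\int\re\big(k_z^w(zu_0+g),\bar zu_0+g\big)\,d\te .
\]
Denote by $I(\si,\te)$ the sum of this integrand and $\te^2e^{-\si\te^2}\|u_0\|^2$, that is
\[
I=\te^2\big((e^{-\si\te^2}-\re k_z)^wu_0,u_0\big)-2\te\,\re\big((\im k_z)^wu_0,g\big)+\big((\re k_z)^wg,g\big).
\]
For $\si\leq1$ we have $|e^{-\si\te^2}-\re k_z|\leq C\si\lr{X}^2e^{-\si\te^2/2}$ and $|\im k_z|\leq C\si|\te|\lr{X}e^{-\si\te^2}$, so $|I|\leq C_Ue^{-\si\te^2/4}$. Thus $I$ is integrable on $(0,\infty)\times\R$. The integral of $\pi^{-1}\te^2e^{-\si\te^2}$ over $(s,\infty)\times\R$ is $(\pi s)^{-1/2}$, and therefore
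\[
\pi(W^wU,U)=\iint I\,d\si d\te=\int\re\big((y,u_0)+(v,g)\big)d\te=\int\big(\|y\|^2+(H_0v,v)\big)d\te ,
\]
where the last equality follows from \eqref{eq:vy}. For $0\leq\te\leq1$, \eqref{eq:vy} also gives $\|u_0\|+\|u_1\|_{\om^{-2}}\leq C(\|y\|+\|v\|)$, since $\psi\in S(\om)$ and $G\in S(\om^2)$ uniformly. Squaring and integrating over these $\te$, we obtain \eqref{eq:weak}.
\end{proof}

\section{Composition with the localized operator}
\label{sec:comp}

Now let $A$ and $E$ satisfy \eqref{eq:AE} and (a), with $\ep\leq\delta$ and $\delta$ small. The constants in this section do not depend on $\ep$ or $\delta$.

\subsection{Substitution of the jet}

The Taylor polynomial of $A$ need not be nonnegative, so we correct its Hessian.

\begin{lem}
\label{lem:jet}
There is a function $\kappa(Y)$ with $0\leq\kappa\leq C\min(\delta,\ep\om)$ and $\nabla\kappa\in S(\ep)$ such that $(A,\nabla A,A''+\kappa I,E)\in\cJ$ at every $Y$.
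\end{lem}

\begin{proof}
Suppose that $f_0+f_1y+f_2y^2+f_3y^3+y^4\geq0$ on $\R$, and put $e=f_2+6\sqrt{f_0}$. We claim that $f_0+f_1y+ey^2\geq0$, and we may assume $f_0>0$. We have
\[
|f_1y+f_3y^3|\leq f_0+f_2y^2+y^4 .
\]
Hence $f_2\geq-2\sqrt{f_0}$ and $e\geq\sqrt{f_0}$. Taking $y=\sqrt e$ and $y=2\sqrt e$ and eliminating $f_1$, we get $|f_3|\leq5\sqrt e$. Taking $y=\sqrt{f_0/e}$, we then get $|f_1|y\leq f_0+ey^2=2f_0$. This is $f_1^2\leq4f_0e$, and the claim follows.

Apply the claim to a multiple of the restriction of $A$ to a line through $Y$. By \eqref{eq:AE} with $|\al|=4$, the polynomial with jet $(A,\nabla A,A''+\kappa I)$ is nonnegative if $\kappa\geq C_1\ep\sqrt A$. By Taylor's formula it is also nonnegative if $\kappa\geq2\delta$. So we can take $\kappa=2\max(2,C_1)\,\delta\ep\om/(\delta+\ep\om)$.
\end{proof}

For a function $f$ on $\cJ$ we write $f^\flat=f(A,\nabla A,A''+\kappa I,E)$.

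\begin{lem}
\label{lem:flat}
If $f\in\Gamma^r$, then $f^\flat\in S(\om^r)$ and $\dif^\al f^\flat-({\mathsf D}^\al f)^\flat\in S(\ep\om^r)$ for all $\al$. Moreover
\begin{equation}
\label{eq:LW}
(\cL W^\flat-R^\flat)_{ij}\in S(\ep\om^{1-i-j}).
\end{equation}
\end{lem}

\begin{proof}
By the chain rule,
\[
\dif_jf^\flat-({\mathsf D}_jf)^\flat=-\kappa(\dif_{V_j}f)^\flat+\dif_j(A''+\kappa I)\cdot(\dif_Qf)^\flat+\dif_jE\,(\dif_Ef)^\flat\in S(\ep\om^r),
\]
and the first assertion follows by induction. By Lemma \ref{lem:moyal}, modulo $S(\ep\om^r)$ the product $E\#f^\flat$ equals $Ef^\flat$, and $A\#f^\flat$ equals the sum of the first three terms of its expansion. In these terms we may replace $\dif^\al f^\flat$ by $({\mathsf D}^\al f)^\flat$ and $A''$ by $A''+\kappa I$, with an error in $S(\ep\om^{r+1})$. What remains is $((A+E)\#f)^\flat$, the product being computed as in Section \ref{sec:W}. The same holds for products on the right. Hence $\cL W^\flat-(\cL W)^\flat$ has the size stated in \eqref{eq:LW}, and $\cL W=R$.
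\end{proof}

\begin{pro}
\label{pro:pos2}
If $\delta$ is small, then $((W^\flat)^wU,U)\geq\frac12c_1\tn{U}_{\om^{-1/2}}^2$ for every $t$.
\end{pro}

\begin{proof}
Let $\Xi=W^\flat-c_1\diag(\om,\om^{-1})*\pi^{-n}e^{-|X|^2}$. By \eqref{eq:wick} we have to show that $(\Xi^wU,U)\geq-\frac12c_1\tn{U}^2_{\om^{-1/2}}$.

Fix $Y_1=(t,X_1)$. The polynomial given by Lemma \ref{lem:jet} at $Y_1$ has the form $\frac12|Q^{1/2}(Y-Y_1)+v|^2+e$ with $e\geq0$ and $|v|^2\leq2A(Y_1)$. Replace $Q^{1/2}$ by $Q_0^{1/2}$, which differs from it by $O(\delta^{1/2})$. We obtain a nonnegative polynomial $A_{X_1}$ with Hessian $Q_0$ and $A_{X_1}(Y_1)=A(Y_1)$, such that at time $t$
\[
|A-A_{X_1}|+|\nabla(A-A_{X_1})|\leq C\delta^{1/2}\lr{X-X_1}^2\om(Y_1).
\]
Let $\Xi_{X_1}$ be defined like $\Xi$, starting from $A_{X_1}$ and $E_0$. Proposition \ref{pro:pos} says that $\Xi_{X_1}^w\geq0$. Both $\om$ and $(1+A_{X_1})^{1/2}$ differ from $\om(Y_1)$ by a factor of at most $C\lr{X-X_1}$. Hence Lemma \ref{lem:flat} and the mean value theorem in $\cJ$, applied to ${\mathsf D}^\al W_{ij}\in\Gamma^{1-i-j}$, give
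\[
(\Xi-\Xi_{X_1})_{ij}\in S\big(\delta^{1/2}\lr{X-X_1}^N\om^{1-i-j}\big).
\]
Take a real $\chi\in C_0^\infty(\R^{2n})$ with $\int\chi^2=1$, and put $\chi_{X_1}=L^{-n}\chi((X-X_1)/L)$ with $L\geq1$. By Lemma \ref{lem:moyal},
\[
(\chi_{X_1}\#\Xi\#\chi_{X_1}-\chi_{X_1}^2\Xi)_{ij}\in S\big(L^{-1-2n}\lr{(X-X_1)/L}^{-2n-2}\om^{1-i-j}\big).
\]
Thus $\int\chi_{X_1}\#\Xi_{X_1}\#\chi_{X_1}\,dX_1$, which is the symbol of a nonnegative operator, differs from $\Xi$ by a matrix whose entries have seminorms at most $C/L+C_L\delta^{1/2}$ in $S(\om^{1-i-j})$. We choose first $L$ and then $\delta$.
\end{proof}

\subsection{Estimate of the remainder}

The symbol $R^\flat$ vanishes where $\mu^\flat=0$, but elsewhere it is not $O(\ep)$. We estimate it after integration in time. In this subsection symbols live on $\R^{2n+2}$ and norms are taken on $\R^{1+n}$. Put
\[
\Om_L=(L^2+A+\tau^2)^{1/2},\quad\Om=\Om_1,\quad\|v\|_+=\|v\|_{\Om\om^{-1/2}},\quad\|v\|_-=\|v\|_{\om^{-1/2}} .
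\]
Choose real $\te,\tilde\te\in C_0^\infty(0,\infty)$ with $\tilde\te=1$ on ${\rm supp}\,\te$ and $\sum_\nu\te(s/\nu)^2=1$ for $0<s\leq1/2$, where $\nu=1,1/2,1/4,\ldots$. Let $\te_\nu=\te(\mu/\nu)$ and $\tilde\te_\nu=\tilde\te(\mu/\nu)$. These are smooth functions on $\cJ$.

\begin{lem}
\label{lem:escape}
For $v\in\cS(\R^{1+n})$ and $v_\nu=(\te_\nu^\flat)^wv$ we have
\[
\|v_\nu\|_{\Om\om^{-3}}^2\leq C\nu^{-N}\big(\ep\|v\|_+^2+\|\hat Pv\|_-\|v\|_++\|\hat Pv\|_-^2\big).
\]
\end{lem}

\begin{proof}
In this proof, both $\lesssim$ and membership of a symbol class allow constants $C\nu^{-N}$ which are independent of $L\geq1$. Let $\Gamma_L$ be the class of functions on $\cJ\times\R_\tau$ with $|\dif_A^j\dif_{V,\tau}^\al\dif_{Q,E}^{\al'}f|\lesssim\Om_L^{-2j-|\al|}$. As in Lemma \ref{lem:flat}, with ${\mathsf D}_\tau=\dif_\tau$,
\begin{equation}
\label{eq:GL}
\dif^\al f^\flat-({\mathsf D}^\al f)^\flat\in S(\ep),\quad |\dif^\al f^\flat|\lesssim\Om_L^{-|\al|}+\ep\lesssim\varrho^{\min(|\al|,4)}\qquad(f\in\Gamma_L),
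\end{equation}
where $\varrho=\Om_L^{-1}+\ep^{1/4}$. By \eqref{eq:AE}, $\varrho$ satisfies the hypothesis of Lemma \ref{lem:FP}.

We first compute for quadratic symbols. By Lemma \ref{lem:real}, the function $\Delta=\ell_+^2+\ell_-^2+q_\perp+L^2$ satisfies $\Om_L^2\lesssim\Delta\lesssim\Om_L^2$ on the support of $\tilde\te_\nu$. Hence
\[
G=\tilde\te_\nu^2\,\frac{\ell_+^2-\ell_-^2}{2\mu\Delta},\qquad g_\pm=\tilde\te_\nu\frac{L\ell_\pm}{\Delta}
\]
belong to $\Gamma_L$. Since $\{q,q_\perp\}=0$ and $q_\perp\geq0$,
\[
\{q,G\}=2\tilde\te_\nu^2\,\frac{(q_\perp+L^2)(\ell_+^2+\ell_-^2)+4\ell_+^2\ell_-^2}{\Delta^2}\geq2(g_+^2+g_-^2).
\]
Further $|\{\ell_\pm,\Delta\}|/\Delta\lesssim1/L$, so that with $\ell=(\ell_+,\ell_-)$
\[
g_+^2+g_-^2+\{g_+,g_-\}\geq\tilde\te_\nu^2L^2\Delta^{-2}\big(|\ell|^2+\mu d-C\nu^{-N}|\ell|/L\big).
\]
If $L\geq C\nu^{-N}$ with suitable $C$ and $N$, the last factor is at least $\mu d/2$. The right-hand side is then at least $g_0^2$, where $g_0=c\nu^{N}\tilde\te_\nu L\Om_L^{-2}\in\Gamma_L$. Consequently
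\[
f=\{q,G\}-\big(g_+^2+g_-^2-\{g_+,g_-\}\big)-g_0^2
\]
is a nonnegative element of $\Gamma_L$.

Put $g=g_++ig_-$. By \eqref{eq:GL} and Lemma \ref{lem:moyal}, the symbol of $i[\hat P,(G^\flat)^w]$ is
\[
\{q,G\}^\flat+S(\ep\Om)=f^\flat+g^\flat\#\bar g^\flat+g_0^\flat\#g_0^\flat+S(\varrho^4)+S(\ep\Om).
\]
Apply this operator to $v_\nu$, take the scalar product with $v_\nu$, and use Lemma \ref{lem:FP} for $f^\flat$. Since $\varrho^4\leq8(\Om_L^{-4}+\ep)$ and $\om^{1/2}\leq\Om^{1/2}\leq\Om\om^{-1/2}$, we find
\[
\|(g_0^\flat)^wv_\nu\|^2\lesssim\|v_\nu\|_{\Om_L^{-2}}^2+\ep\|v_\nu\|_+^2+\|\hat Pv_\nu\|_-\|v_\nu\|_+ .
\]
Now $\nabla\te_\nu^\flat\in S(\ep)$, so that $((1-\tilde\te_\nu^\flat)\Om_L^{-2})\#\te_\nu^\flat\in S(\ep)$, while $\Om_L^2\#\Om_L^{-2}-1\in S(L^{-2})$. For large $L$ this gives
\[
L^2\|v_\nu\|^2_{\Om_L^{-2}}\lesssim\|(g_0^\flat)^wv_\nu\|^2+L^2\ep^2\|v\|^2 .
\]
We fix $L=C\nu^{-N}$ so large that $\|v_\nu\|^2_{\Om_L^{-2}}$ can be absorbed. Since $\Om_L\leq L\Om$, $\|v_\nu\|_+\lesssim\|v\|_+$ and $\|\hat Pv_\nu\|_-\lesssim\|\hat Pv\|_-+\ep\|v\|_+$, we obtain
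\[
\|v_\nu\|_{\Om^{-2}}^2\lesssim\ep\|v\|_+^2+\|\hat Pv\|_-\|v\|_+ .
\]
Finally, $D_t^2=(A+E)^w-\hat P$ implies $\|v_\nu\|_{m\Om^2}\leq C(\|\hat Pv_\nu\|_m+\|v_\nu\|_{m\om^2})$ for any weight $m$. Using this with $m=\om^{-4}$ and then with $m=\om^{-2}\Om^{-2}$, we get $\|v_\nu\|_{\Om\om^{-3}}\leq C(\|\hat Pv_\nu\|_-+\|v_\nu\|_{\Om^{-2}})$.
\end{proof}

For $u\in C_0^\infty(\R;\cS)$ and $U=(u,D_tu)$ put
\[
\cN^2=\int e^{-2\ga t}\tn{U}_{\om^{-1/2}}^2dt,\qquad\cF^2=\int e^{-2\ga t}\|\hat Pu(t)\|_{\om^{-1/2}}^2dt,
\]
where the norms under the integral signs are taken at fixed $t$. Let $\bar\mu=\sup\mu^\flat$. Since $\mu(Q_0)=0$, we have $\bar\mu\to0$ as $\delta\to0$.

\begin{pro}
\label{pro:R}
For $\ga\geq\ep$ we have
\[
\Big|\int e^{-2\ga t}((R^\flat)^wU,U)\,dt\Big|\leq C\bar\mu\,(\ga\cN^2+\ga^{-1}\cF^2).
\]
\end{pro}

\begin{proof}
For $\ga\geq1$ it suffices to note that $R^\flat\in S(\bar\mu\om^{-1})$. Let $\ga\leq1$ and $v=e^{-\ga t}u$. Then
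\[
e^{-\ga t}U=(v,(D_t-i\ga)v),\qquad\hat Pv=e^{-\ga t}(\hat Pu-2i\ga D_tu+\ga^2u),
\]
so $\|v\|_+\leq C\cN$ and $\|\hat Pv\|_-\leq C(\cF+\ga\cN)$. By Proposition \ref{pro:W}, the seminorms of $R_\nu=\tilde\te_\nu R$ in $\Gamma^{-6}$ are $O(\nu^l)$ for every $l$. Hence
\[
R^\flat=\sum_{\nu\leq C\bar\mu}(\te_\nu^2R_\nu)^\flat=\sum_{\nu\leq C\bar\mu}\big(\te_\nu^\flat\#R_\nu^\flat\#\te_\nu^\flat+S(\ep\nu^l\om^{-6})\big),
\]
and the integral is bounded by $C_l\sum_{\nu\leq C\bar\mu}\nu^l(\|v_\nu\|_{\Om\om^{-3}}^2+\ep\cN^2)$. We apply Lemma \ref{lem:escape} and take $l=N+1$.
\end{proof}

\section{Energy estimates and existence of solution}

\subsection{Proof of Proposition \ref{pro:local}}

\emph{Case} (a). We have $D_tU={\mathcal A}^wU-(0,\hat Pu)$. Differentiate $((W^\flat)^wU,U)$ in $t$, multiply by $e^{-2\ga t}$ and integrate. By \eqref{eq:LW} and Propositions \ref{pro:pos2} and \ref{pro:R},
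\[
c_1\ga\cN^2\leq C\ep\cN^2+C\cF\cN+C\bar\mu(\ga\cN^2+\ga^{-1}\cF^2).
\]
Fix $\delta$ so small that $C\bar\mu\leq c_1/4$. If $\ga/\ep$ is large, we get $\ga\cN\leq C\cF$, which is \eqref{eq:local}.

\medskip
\emph{Case} (b). For $Q=Q_0$ the function $f$ of Lemma \ref{lem:real} has the form $z\cdot\nabla A$ with a constant vector $z$. Define $f=z\cdot\nabla A$ for the present $A$. Then $|f|\leq C\sqrt A$, $\nabla f=Q_0z+O(\delta)$ and $f''\in S(\ep)$. Let $\mathsf h$ be the Hamilton vector of $f(t,\cdot)$ in $X$, and put
\[
\psi=\{A,f\}/2=-{\mathsf h}\cdot\nabla_XA/2,\qquad a_1=A''{\mathsf h}\cdot{\mathsf h}/2 .
\]
Fix $\vartheta$ with $(1-d/2)^{1/2}<\vartheta<1$. If $\delta$ is small, then $|A''(Y'){\mathsf h}(Y)\cdot{\mathsf h}(Y)|\leq2\vartheta^2$ for all $Y,Y'$. Hence $0\leq A(Y+s{\mathsf h})\leq A-2s\psi+\vartheta^2s^2$ for all $s$, and
\begin{equation}
\label{eq:space}
\psi^2\leq\vartheta^2A,\qquad|a_1|\leq\vartheta^2,\qquad\dif_tf\geq(1+\vartheta)/2 .
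\end{equation}
With a large $L$ put
\[
m=\exp\big(-L^2\,{\rm arsinh}(f/L)\big),\qquad h=L^2(L^2+f^2)^{-1/2},\qquad h_1=h\,\dif_tf,
\]
so that $dm/df=-hm$. We compute modulo $S(\ep m\om)$, with constants depending on $L$. We have $\psi''\in S(\ep\om)$ and $\{\psi,f\}-a_1\in S(\ep\om)$, and Lemmas \ref{lem:moyal} and \ref{lem:func} give
\begin{gather*}
m\#(A+E)\equiv(A+E)\#m-2ih\psi m,\\
(h\psi)\#m\equiv\psi\#(hm)-\frac{a_1}{2i}\frac{dh}{df}m\equiv h\psi m-\frac{a_1}{2i}h^2m .
\end{gather*}
In the same way $D_tm-ih_1\#m\in S(\ep m)$ and $m^{-1}\#m-1\in S(\ep)$. Thus $v_j=m^wD_t^ju$ satisfy
\begin{align*}
D_tv_0&=ih_1^wv_0+v_1,\\
D_tv_1&=ih_1^wv_1+(A+E-2ih\psi-a_1h^2)^wv_0-m^w\hat Pu,
\end{align*}
up to an error whose $\tn{\cdot}_1$ norm is at most $C_L\ep\tn{U}_m$.

Put $\La=(A+\vartheta^2h^2)^{1/2}$ and write $A-2ih\psi-a_1h^2=\La^2+r\La$. By \eqref{eq:space}, $|r|\leq2\vartheta h$. Uniformly in $L$ and $\ep\leq1/L$ we have $\La\geq c(L^2+f^2)^{1/2}$, hence $h\La\geq cL^2$, and
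\[
\nabla\La\in S(1),\qquad\nabla h_1,\ \nabla r\in S(h/L).
\]
Therefore $y=(\La^wv_0,v_1)$ satisfies
\[
D_ty=\begin{pmatrix}ih_1&\La\\ \La+r&ih_1\end{pmatrix}^wy+r_1^wv_0-(0,m^w\hat Pu),\qquad r_1\in S(h\La/L),
\]
up to an error whose $L^2$ norm is at most $C_L\ep\tn{U}_m$. Moreover $\La^{-1}\#\La-1\in S(L^{-2})$, so $\|v_0\|_{h^{1/2}\La}\leq C\|y\|_{h^{1/2}}$ for large $L$. By \eqref{eq:wick} and \eqref{eq:space},
\[
\frac d{dt}\|y\|^2\leq-(1-\vartheta-C/L)\|y\|_{h^{1/2}}^2+C_L\big(\ep\tn{U}_m+\|\hat Pu\|_m\big)\|y\| .
\]
Fix $L$ so that the first term is nonpositive. For small $\ep$ we have $\|y\|\approx\tn{U}_m$. Multiplying by $e^{-2\ga t}$ and integrating, we obtain \eqref{eq:local}.

\medskip
\emph{Case} (c). Take $m=1$ and $y=(\om^wu,D_tu)$. We have $\om^{-1}\#\om-1\in S(\ep^2)$, and $\dif_t\om$ and $\om\#\om-A-E$ belong to $S(1)\subset S(\ep\om)$. Hence $\|y\|\approx\tn{U}_1$ and $\frac d{dt}\|y\|^2\leq C(\ep\|y\|+\|\hat Pu\|)\|y\|$, which gives \eqref{eq:local}.\qed

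\subsection{Proof of Theorem \ref{thm:main}}

Let $P$ be the global operator \eqref{eq:P}. For $\kappa>0$ the operator $P_\kappa=P+\kappa|D_x|^2$ is strictly hyperbolic.

\begin{pro}
\label{pro:global}
There are $\kappa_0>0$, $M>0$ and $K\geq M+1$ such that for all $s\in\R$ and $T>0$ one can find $C$ and $\ga_0$ with
\begin{equation}
\label{eq:global}
\ga^2\int e^{-2\ga t}\|U\|_{H^{s-Kt}}^2dt\leq C\int e^{-2\ga t}\|P_\kappa u\|_{H^{s+M-Kt}}^2dt
\end{equation}
for $\ga\geq\ga_0$, $0\leq\kappa\leq\kappa_0$ and $u\in C_0^\infty(\{|t|<T\})$. Here $U=(u,D_tu)$.
\end{pro}

\begin{proof}
Put $a_\kappa=a+\kappa|\xi|^2$, and for a symbol $g(Y)$ write $g_\la=g(t,x,\xi/\la)^w$. Let $a(Y_0)=0$, $1/2\leq|\xi_0|\leq2$, $Q_0=a''(Y_0)$ and $E_0=\re b(Y_0)$. Let $\chi_r=\chi((Y-Y_0)/r)$, where $\chi\in C_0^\infty$, $0\leq\chi\leq1$ and $\chi=1$ on the unit ball. For $\kappa\leq r^3$ define
\begin{gather*}
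\tilde a=\chi_ra_\kappa+\tfrac12(1-\chi_r)Q_0(Y-Y_0)\cdot(Y-Y_0),\qquad\tilde b=\chi_rb+(1-\chi_r)b(Y_0),\\
A(Y)=\la\tilde a(Y_0+\la^{-1/2}Y),\qquad E(Y)=\tilde b(Y_0+\la^{-1/2}Y),\qquad\ep=\la^{-1/2}/r .
\end{gather*}
Then \eqref{eq:AE} holds with constants independent of $r$, and $A''-Q_0$ and $E-b(Y_0)$ are $O(r)$. We fix $r$ small. If $Y_0$ is effectively hyperbolic, we are in case (b). Otherwise \eqref{eq:hyp} shows that $A$ and $\re E$ are as in case (a) and that $\im E\in S(\ep\om)$. Near any set of the form $\{a\geq c,\ 1/2\leq|\xi|\leq2\}$ we use instead $\tilde a=\tilde\chi a_\kappa+1-\tilde\chi$ and $\tilde b=\tilde\chi b$, with a cutoff $\tilde\chi$, $Y_0=0$ and $\ep=\la^{-1/2}$. This is case (c).

In each case a translation, a modulation and the dilation of $(t,x)$ by $\la^{1/2}$ transform
\[
\tilde P=-D_t^2+(\la^2\tilde a+\la\tilde b)_\la+b_0D_t+b_1
\]
into $\la(\hat P+r_0^w+r_1^wD_t)$, where $r_0\in S(\ep\om)$, $r_1\in S(\ep)$ and $\hat P$ is covered by Proposition \ref{pro:local}. The terms $r_j$ can be absorbed in \eqref{eq:local}.

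Let $\te(\xi)$, supported in $1/2\leq|\xi|\leq2$, generate a dyadic partition of unity. By compactness $\te$ is a finite sum of symbols $\te_j(Y)$ with bounded derivatives, such that one of the pairs $(\tilde a,\tilde b)$ equals $(a_\kappa,b)$ near ${\rm supp}\,\te_j$. This determines $\kappa_0$. Choose $\chi_j$ supported where the two pairs agree and in $1/4\leq|\xi|\leq4$, and $0\leq\psi_j\leq1$, so that $\psi_j=0$ near ${\rm supp}\,\te_j$ and $\psi_j=1$ near ${\rm supp}(1-\chi_j)$. Near ${\rm supp}\,\chi_j$ we have $\om\leq C\la^{1/2}$. So there is $l$ such that $\la^{-l}\leq m\leq m\om\leq\la^l$ there, for all $j$ and large $\la$. Put $M=2l+1$ and $e_j=\la^{-M\psi_j}$.

In the rescaled variables $e_j$ is a weight, uniformly in $\la$. Indeed its values at two points differ by a bounded factor if their distance is at most $\ep^{-1/2}$, and by a factor of at most $\la^M$ otherwise. Moreover $\nabla e_j^{\pm1}\in S(\ep\log\la\,e_j^{\pm1})$. Hence, for large $\la$,
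\[
\tn{U}_{me_j}\leq C\tn{(e_j^wu,D_te_j^wu)}_m,\qquad\|[\hat P,e_j^w]u\|_m\leq C\ep\log\la\,\tn{U}_{me_j} .
\]
So \eqref{eq:local} holds with $me_j$ in place of $m$ when $\ga\geq C\ep\log\la$. In the original time variable this condition is $\ga\geq K\log\la$, and we can take $K\geq M+1$.

We apply the resulting estimate to $(\chi_j)_\la u$. The operator $\la^{-1}(\tilde P(\chi_j)_\la-(\chi_j)_\la P_\kappa)$ is of first order in $D_t$. Its coefficients are bounded semiclassical symbols whose expansions are supported in ${\rm supp}\,d\chi_j$, where $me_j\leq\la^{l-M}$. On the other hand $me_j\geq\la^{-l}$ and $\chi_j=1$ near ${\rm supp}\,\te_j$. The rescaling of $\ga$ and of $D_t$ costs a factor $\la$. Let $\Theta\in C_0^\infty(\R^n\setminus0)$ be $1$ for $1/8\leq|\xi|\leq8$, and let $\|\cdot\|_{(\ga)}$ be the norm of $L^2(e^{-2\ga t}dtdx)$. Summing over $j$, we obtain for $\la\geq\la_0$, $\ga\geq K\log\la$ and every $N$
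\[
\ga\|\te_\la U\|_{(\ga)}\leq C\la^M\|\Theta_\la P_\kappa u\|_{(\ga)}+C\|\Theta_\la U\|_{(\ga)}+C_N\la^{-N}\|\lr{D_x}^{-N}(U,P_\kappa u)\|_{(\ga)} .
\]
Replace $\ga$ by $\ga+K\log\la$, multiply by $\la^s$, square and sum over dyadic $\la\geq\la_0$, taking $N>|s|+KT+1$. The remaining low frequency part $U^0$ of $U$ satisfies, by the equation,
\[
\ga\|U^0\|_{(\ga)}\leq\|D_tU^0\|_{(\ga)}\leq C_N\|\lr{D_x}^{-N}(U,P_\kappa u)\|_{(\ga)} .
\]
We arrive at \eqref{eq:global} with the additional term $C\int e^{-2\ga t}\|U\|_{H^{s-Kt}}^2dt$ on the right, and this term is absorbed for large $\ga$.
\end{proof}

Let $f\in C_0^\infty(\R^{1+n})$, and for $0<\kappa\leq\kappa_0$ let $u_\kappa$ be the forward solution of $P_\kappa u_\kappa=f$. It is smooth and supported in ${\rm supp}f+\{|x|\leq ct\}$, with $c$ independent of $\kappa$. Take any $T$ so large that $f=0$ and $P=-D_t^2+|D_x|^2$ for $t\geq T$. Apply \eqref{eq:global} to $\chi(t)u_\kappa$, where $\chi=1$ for $t\leq T+2$ and $\chi=0$ for $t\geq T+3$. For $t,t'\in[T,T+3]$ the wave equation gives $\|U_\kappa(t)\|_{H^r}\leq C\|U_\kappa(t')\|_{H^{r+1}}$. Since $K\geq M+1$, the term $[P_\kappa,\chi]u_\kappa$ contributes at most
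\[
C\int_{T+2}^{T+3}e^{-2\ga t}\|U_\kappa\|_{H^{s+M-Kt}}^2dt\leq C'\int_T^{T+1}e^{-2\ga t}\|U_\kappa\|_{H^{s-Kt}}^2dt,
\]
which is absorbed for large $\ga$. As $s$ and $T$ are arbitrary, the equation shows that $u_\kappa$ is bounded in $C^\infty(\R^{1+n})$. Letting $\kappa\to0$ along a subsequence, we get a smooth solution of $Pu=f$ supported in ${\rm supp}f+\{|x|\leq ct\}$. Borel's lemma and a cutoff reduce the problem with Cauchy data at $t=t_0$ to this one.

Condition \eqref{eq:hyp} is preserved under $t\mapsto-t$ and under passage to the adjoint. So for $g\in C_0^\infty$ there is also a smooth solution of $P^*v=g$ supported in ${\rm supp}\,g+\{|x|\leq-ct\}$. With a larger $c$, these statements remain true near the origin in the original coordinates. Suppose that $Pu=0$ in ${\mathcal D}=\{t\geq t_0,\ |x|\leq c(T-t)\}$, with $T$ small, and that $u$ has zero Cauchy data. For $g$ supported in the interior of $\mathcal D$, Green's formula in $\mathcal D$ gives $(u,g)=(Pu,v)=0$. Hence $u=0$, and Theorem \ref{thm:main} is proved.\qed

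\section{Appendix}

We state the calculus on $\R^{2n}$; it is also used on $\R^{2n+2}$. A positive function $m$ is a \emph{weight} if $m(X)\leq Cm(X')\lr{X-X'}^N$, and $f\in S(m)$ means that $|\dif^\al f|\leq C_\al m$ for all $\al$. Dependence on parameters is always assumed to be uniform.

\subsection{Composition formula}

Let $\#_h$ be the Weyl product with Planck constant $h$, so that $\#_1=\#$ and $\#_0$ is the ordinary product. It is continuous from $S(m_1)\times S(m_2)$ to $S(m_1m_2)$, uniformly for $0\leq h\leq1$ (\cite[Chapter 4]{Zw}), and
\begin{equation}
\label{eq:dh}
\dif_h(f\#_hg)=\frac1{2i}\sum_j(\dif_{\xi_j}f\#_h\dif_{x_j}g-\dif_{x_j}f\#_h\dif_{\xi_j}g).
\end{equation}
Taylor's formula in $h$ gives

\begin{lem}
\label{lem:moyal}
Let $f$ and $g$ be symbols whose derivatives of order $l$ lie in $S(m_1)$ and $S(m_2)$ respectively. Then $f\#g$ differs from the sum of the first $l$ terms of the expansion $fg+\{f,g\}/2i+\cdots$ by an element of $S(m_1m_2)$.
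\end{lem}

\begin{lem}
\label{lem:func}
Let $f$ be real with $\nabla f\in S(1)$ and $f''\in S(\ep)$, and let $|g_j^{(l)}(f)|\leq C_lm_j$ for all $l$. Then $g_1(f)\#g_2(f)-g_1(f)g_2(f)\in S(\ep m_1m_2)$.
\end{lem}

\begin{proof}
Modulo $S(\ep m_1m_2)$ we have, by Lemma \ref{lem:moyal} for $\#_h$ and associativity,
\[
\dif_ig_1(f)\#_h\dif_jg_2(f)\equiv g_1'(f)\#_h\dif_if\#_h\dif_jf\#_hg_2'(f)\equiv g_1'(f)\#_h(\dif_if\,\dif_jf)\#_hg_2'(f).
\]
The last expression is symmetric in $i,j$, so the terms in \eqref{eq:dh} cancel.
\end{proof}

\subsection{Norms and lower bounds}

Let $\varphi_X$ be the normalized Gaussian coherent state centered at $X$. Put ${\mathcal T}u(X)=(2\pi)^{-n/2}(u,\varphi_X)$ and $\|u\|_m=\|m\,{\mathcal T}u\|_{L^2(\R^{2n})}$, so that $\|u\|_1=\|u\|$ is the $L^2$ norm. For $f\in S(m_1)$, integration by parts gives $|(f^w\varphi_X,\varphi_{X'})|\leq C_lm_1(X)\lr{X-X'}^{-l}$. By Schur's lemma,
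\[
\|f^wu\|_m\leq C\|u\|_{mm_1},\qquad|(f^wu,v)|\leq C\|u\|_m\|v\|_{m_1/m}.
\]
In particular $\|f^wu\|_m\approx\|u\|_{mm_1}$ if $g\#f-1$ is small in $S(1)$ for some $g\in S(1/m_1)$. Moreover
\begin{equation}
\label{eq:wick}
\int f\,{\mathcal T}u\,\overline{{\mathcal T}v}\,dX=(\tilde f^wu,v),\qquad\tilde f=f*\pi^{-n}e^{-|X|^2},
\end{equation}
and $\tilde f-f\in S(m)$ if $\nabla f\in S(m)$. On $\R^{1+n}$ one has $\|v\|_{m\lr{\tau}^l}\approx\|v\|_m+\|D_t^lv\|_m$. If $m$ is independent of $\tau$, Plancherel's theorem gives $\|v\|_m^2\approx\int\|v(t)\|_{m(t,\cdot)}^2dt$.

We use Bony's form of the Fefferman-Phong inequality (\cite{Bo}; see also \cite{LM}): if $f\geq0$ and $\dif^\al f$ is bounded for every $|\al|\geq4$, then $f^w\geq-C$, where $C$ is controlled by finitely many of these bounds.

\begin{lem}
\label{lem:FP}
Let $\varrho\leq2$ be a weight with $|\dif^\al\varrho|\leq C_\al\varrho^{1+\min(|\al|,4)}$. If $f\geq0$ and $|\dif^\al f|\leq C'_\al\varrho^{\min(|\al|,4)}$, then $(f^wu,u)\geq-C\|u\|_{\varrho^2}^2$, where $C$ is at most a constant times the sum of finitely many $C'_\al$.
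\end{lem}

\begin{proof}
The function $f_1=\varrho^{-4}f$ satisfies $|\dif^\al f_1|\leq C\varrho^{\min(|\al|,4)-4}$, so $f_1^w\geq-C$. In the expansion of $\varrho^2\#f_1\#\varrho^2$ the first order terms cancel, and Lemma \ref{lem:moyal} gives $\varrho^2\#f_1\#\varrho^2-f\in S(\varrho^4)$.
\end{proof}

\end{document}
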